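\documentclass[10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbf{S}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\H}{\mathsf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\btau}{{\boldsymbol{\tau}}}
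\newcommand{\pc}{\psi_\circ}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HJ}{\mathrm{HJ}}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Hamilton--Jacobi equations and the free energy conjecture]{Hamilton--Jacobi equations from spin glasses: minimax solutions and a counterexample to the free energy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the well-posedness theorem of Chen and Xia for the Hamilton--Jacobi equation of mean-field spin glasses. The solution is characterized among all functions by two inequalities that involve no derivative and no regularization, and the initial condition may be Lipschitz in $L^r$ for any $r\in[1,2]$, under a matching growth condition on the nonlinearity. With no convexity assumption, the solution is given by an iterated max-min formula. Finite-dimensional approximations converge along arbitrary partitions, and we find their optimal rate when $r=1$. We then disprove the conjecture that this solution is always the limit free energy. The counterexample is a bipartite model with no external field, in which each layer has a symmetric spin distribution on four points.
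\end{abstract}

\maketitle

\section{Introduction}

Hamilton--Jacobi equations entered spin glass theory with the work of Guerra~\cite{Gue}. Mourrat~\cite{Mou22,Mou21,Mou23} proposed to use them to describe the free energy of models that the Parisi formula does not cover. For spins in $\R^D$, the equation is
\begin{align}\label{e.HJ}
\partial_t f-\int_0^1\xi(\nabla f)=0\quad\text{on }\R_+\times\cC,\qquad f(0,\cdot)=\psi .
\end{align}
Here $\xi$ is the covariance function of the Hamiltonian, and $\cC$ is the cone of square-integrable increasing paths from $[0,1)$ to the positive semi-definite $D\times D$ matrices. Such paths are the quantile functions of monotone probability measures.

Chen and Xia~\cite[Theorems~1.1 and~4.7]{CX} proved that, after a regularization of the nonlinearity, \eqref{e.HJ} has a unique Lipschitz viscosity solution when $\psi$ is monotone and Lipschitz in $L^1$. They showed that it is the limit of finite-dimensional approximations along uniform partitions, and that it has a variational representation if $\xi$ or $\psi$ is convex.

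The reason to study this solution is the following conjecture, which goes back to~\cite{Mou22,Mou21} and is stated in this form in~\cite[Conjecture~1.2]{CHI}. Let $\bar F_N:\R_+\times\cC\to\R$ be the enriched free energy of a model with i.i.d.\ spins in the unit ball, and let $\psi=\bar F_1(0,\cdot)$. The conjecture is that
\begin{align}\label{e.conj}
\lim_{N\to\infty}\bar F_N(t,0)=f(t,0),\quad\forall t\geq0 .
\end{align}
The bound $\liminf_N\bar F_N\geq f$ always holds~\cite{Mou21,Mou23}. We sharpen the theorem of Chen and Xia, and we use the sharper version to show that~\eqref{e.conj} is false.

Write $\bxi(p)=\int_0^1\xi(p(s))\d s$. Given bounded convex sets $\cB\subset\cC$ of slopes and $\cV\subset\cC$ of velocities, we define
\begin{align}\label{e.T}
\begin{split}
T^-_\tau g(\mu)&=\sup_{p\in\cB}\inf_{v\in\cV}\left\{g(\mu+\tau v)-\tau\la v,p\ra+\tau\bxi(p)\right\},\\
T^+_\tau g(\mu)&=\inf_{p\in\cB}\sup_{v\in\cV}\left\{g(\mu+\tau v)-\tau\la v,p\ra+\tau\bxi(p)\right\}.
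\end{split}
\end{align}
Our assumption (A), stated in Section~\ref{s.setting}, asks in particular that $\psi$ be $R$-Lipschitz in $L^r$ for some $r\in[1,2]$. The case $r=R=1$ is exactly the assumption of~\cite[Theorem~4.7]{CX}. For a partition $j$ of $[0,1)$, we denote by $\|j\|$ its mesh, by $\mu^{(j)}$ the average of $\mu$ over its cells, and by $f_j$ the solution of the corresponding finite-dimensional equation.

\begin{theorem}\label{t.pde}
Assume {\rm(A)}, and let $\cB$, $\cV$, $\Lambda$ be as in Lemma~\ref{l.admissible}. There is exactly one function $f:\R_+\times\cC\to\R$ such that $f(0,\cdot)=\psi$ and
\begin{align}\label{e.minimax}
T^-_\tau f(t,\cdot)\leq f(t+\tau,\cdot)\leq T^+_\tau f(t,\cdot),\quad\forall t,\tau\geq0 .
\end{align}
Moreover,
\begin{enumerate}
\item $f$ is a Lipschitz viscosity solution of $\partial_tf-\H(\nabla f)=0$ for every continuous $\cC^*$-increasing $\H$ equal to $\bxi$ on $\cB$, and if $r=R=1$ it is the solution of~\cite[Theorem~4.7]{CX};
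\item there is $C<\infty$ such that, for all $t\geq0$ and $n\geq1$,
\[
0\leq f(t,\cdot)-\big(T^-_{t/n}\big)^n\psi\leq Ct\,n^{-1/2};
\]
\item $f_j(t,\mu^{(j)})\to f(t,\mu)$ as $\|j\|\to0$, and if $r=1$, then for every partition $j$,
\begin{align}\label{e.rate}
0\leq f(t,\mu)-f_j\big(t,\mu^{(j)}\big)\leq R\,\big|\mu-\mu^{(j)}\big|_{L^1}+\tfrac12R\Lambda\sqrt D\,t\,\|j\| ,
\end{align}
where the order $t\|j\|$ cannot be improved, even at $\mu=0$.
\end{enumerate}
\end{theorem}

Uniqueness here needs no continuity or growth condition on $f$, and the representation in~(2) needs no convexity. For bounded $\mu$, the error in~\eqref{e.rate} is $O(\|j\|)$. The proof of~\cite[Proposition~3.10]{CX} gives $O(\|j\|^{1/2})$ when $r=1$, is limited to uniform partitions, and excludes $r=2$.

Our second result concerns the bipartite model, for which $D=2$ and $\xi(a)=a_{11}a_{22}$. If the two layers have spin distributions $\pi_1$ and $\pi_2$, then
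\begin{align}\label{e.FN}
\bar F_N(t,0)=-\frac1N\E\log\iint\exp\bigg(\sqrt{\frac{2t}N}\sum_{i,k=1}^Ng_{ik}\sigma_{1,i}\sigma_{2,k}-\frac tN|\sigma_1|^2|\sigma_2|^2\bigg)\d\pi_1^{\otimes N}(\sigma_1)\,\d\pi_2^{\otimes N}(\sigma_2),
\end{align}
where the $g_{ik}$ are independent standard Gaussians.

\begin{theorem}\label{t.counter}
There are symmetric probability measures $\pi_1,\pi_2$, each supported on four points of $[-\frac12,\frac12]$, and $t>0$ such that the viscosity solution $f$ of~\eqref{e.HJ} with $\psi=\bar F_1(0,\cdot)$ satisfies
\[
\liminf_{N\to\infty}\bar F_N(t,0)>f(t,0).
\]
\end{theorem}

Let us describe the mechanism. Up to scaling, the first layer consists of Ising spins and a few very large spins. The large spins act on the second layer as a Gaussian field of variance proportional to some $a\geq0$, and the free energy is nearly a minimum over $a$ of solutions of~\eqref{e.HJ}. We tune the second layer so that two values of $a$ attain this minimum. The minimum then has a concave kink, at which the gradient jumps by a pair of paths $(\Delta_1,\Delta_2)$. A viscosity solution can have such a kink only if $\la\Delta_1,\Delta_2\ra\leq0$. We arrange that one phase breaks replica symmetry while the other nearly preserves it, and this forces $\la\Delta_1,\Delta_2\ra>0$.

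In Section~\ref{s.pde}, we prove Theorem~\ref{t.pde} and a comparison principle with a quantitative gain. In Section~\ref{s.spin}, we prove Theorem~\ref{t.counter}. The input on replica symmetry breaking is proved in Appendix~\ref{s.rsb}.

\subsection{Related works}

We begin with the conjecture. It is true when $\xi$ is convex on positive semi-definite matrices~\cite{Mou22,MP,CM25}. For non-convex $\xi$, it has been proved for multi-species models with centered Ising spins~\cite{CIM}, and for bipartite models in which one layer has centered Ising spins and the other is arbitrary~\cite{CM26}. Its analogue for multi-species spherical models also holds~\cite{CMsph}. Theorem~\ref{t.counter} shows that the restriction on the first layer in~\cite{CM26} cannot simply be dropped. Its proof uses the free energy formula of~\cite{CM26} and a convexity theorem from~\cite{CIM,HoConc}.

In general, the limit free energy exists~\cite{HoConv} and is a critical value of an explicit functional~\cite{CM25}. Chen, Ho and Issa~\cite{CHI} identify it as a minimum, over empirical spin distributions, of an entropy plus the solution of~\eqref{e.HJ} with a constrained initial condition. They leave open whether this minimum equals $f(t,0)$, and Theorem~\ref{t.counter} answers this negatively. That viscosity solutions might be the wrong notion was raised as a possibility in~\cite{CX,Env}. Our example has non-constant self-overlap. It does not decide~\eqref{e.conj} for $\pm1$ spins in an external field, whose free energy is computed in~\cite{BM}.

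On the PDE side, \eqref{e.minimax} adapts Subbotin's minimax solutions~\cite{Sub}, and the proof of Lemma~\ref{l.gap} is a form of the extremal aiming of Krasovskii and Subbotin~\cite{KS}. Max-min representations in finite dimensions are classical~\cite{ES,Sou}. What makes these ideas work here is that slopes and velocities can both be kept inside $\cC$. A different representation of the solution of~\eqref{e.HJ}, in terms of a non-explicit measure, is given in~\cite{Env}. The use of monotonicity to dispense with boundary conditions follows~\cite{CN,CX}. Finally, it is known in finite dimensions that variational and viscosity solutions of non-convex equations can differ; see~\cite{Wei,Roos}. Theorem~\ref{t.counter} exhibits a discrepancy of this kind in a spin glass.

\subsection{General setting and definitions}\label{s.setting}

Let $\S^D$ be the space of symmetric $D\times D$ matrices with the Frobenius norm, ordered by the cone $\S^D_+$ of positive semi-definite matrices. Let $\cH=L^2([0,1);\S^D)$, with inner product $\la\cdot,\cdot\ra$ and norm $|\cdot|_\cH$. Let $\cC\subset\cH$ be the closed convex cone of right-continuous increasing $\S^D_+$-valued paths, and let $\cC^*=\{\kappa\in\cH:\la\kappa,\mu\ra\geq0,\ \forall\mu\in\cC\}$.

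A function $g$ is \emph{$\cC^*$-increasing} if $g(\iota)\geq g(\kappa)$ whenever $\iota-\kappa\in\cC^*$. We call $\xi$ \emph{proper} if $\xi$ and $\xi(\cdot+b)-\xi$ are increasing on $\S^D_+$ for every $b\in\S^D_+$. We write $r^*$ for the conjugate exponent of $r$.

\begin{enumerate}
\item[(A)] The function $\xi:\R^{D\times D}\to\R$ is locally Lipschitz and proper. The function $\psi:\cC\to\R$ is $\cC^*$-increasing, and $|\psi(\mu)-\psi(\nu)|\leq R|\mu-\nu|_{L^r}$ for some $R>0$ and $r\in[1,2]$. If $r>1$, the Lipschitz constant of $\xi$ on $\{a\in\S^D_+:|a|\leq x\}$ is $O(x^{r^*/2})$ as $x\to\infty$.
\end{enumerate}
For quadratic $\xi$, the last condition holds for every $r\in(1,2]$.

For a partition $j$ of $[0,1)$ into finitely many intervals, let $\cH^j\subset\cH$ be the space of paths that are constant on its cells. Then $\kappa^{(j)}$ is the orthogonal projection of $\kappa$ onto $\cH^j$, and $\kappa^{(j)}\to\kappa$ as $\|j\|\to0$. Set $\cC^j=\cC\cap\cH^j$. By~\cite[Lemma~3.5]{CX}, the dual cone of $\cC^j$ in $\cH^j$ is $\cC^*\cap\cH^j$, and
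\begin{align}\label{e.proj}
\mu^{(j)}\in\cC,\qquad\mu-\mu^{(j)}\in\cC^*,\qquad\forall\mu\in\cC .
\end{align}

Let $\H:\cH\to\R$ be continuous. As in~\cite[Definition~1.4]{CX}, a continuous $f:\R_+\times\cC\to\R$ is a \emph{viscosity solution} of $\HJ(\H)$ if $\partial_t\phi\leq\H(\nabla\phi)$ at every local maximum of $f-\phi$ in $(0,\infty)\times\cC$, and $\partial_t\phi\geq\H(\nabla\phi)$ at every local minimum. The test functions $\phi$ are continuously differentiable and have a quadratic Taylor remainder at each point. We use three facts from~\cite{CX}.
\begin{enumerate}
\item[(R1)] If $\H$ is locally Lipschitz, a Lipschitz viscosity solution of $\HJ(\H)$ is determined by its initial condition \cite[Proposition~3.8]{CX}.
\item[(R2)] The solution in~\cite[Theorem~4.7]{CX} is the Lipschitz viscosity solution of $\HJ(\H)$ for a Lipschitz $\cC^*$-increasing $\H$ equal to $\bxi$ on $\{p\in\cC:|p|_{L^\infty}\leq1\}$ \cite[Lemma~4.6]{CX}.
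\item[(R3)] Under (A), there is a unique Lipschitz $f_j:\R_+\times\cC^j\to\R$ that is $\cC^*$-increasing in space, equals $\psi$ at time $0$, and is a viscosity solution of $\partial_tf_j=\bxi(\nabla f_j)$ in the interior of $\cC^j$ \cite[Theorem~2.2]{CX}.
\end{enumerate}

\section{Equations on an infinite-dimensional cone}\label{s.pde}

\subsection{Preliminaries}

\begin{definition}
A pair $(\cB,\cV)$ of nonempty closed bounded convex subsets of $\cC$ is \emph{admissible} if $\bxi$ is finite on $\cB$ and, for all $p,p'\in\cB$, there is $v\in\cV$ such that
\begin{align}\label{e.mv}
\bxi(p)-\bxi(p')=\la v,p-p'\ra .
\end{align}
\end{definition}

In this case, $\bxi$ is Lipschitz and bounded on $\cB$. We set $\omega(\kappa)=\sup_{p\in\cB}\la p,\kappa\ra$, and we let $\cA$ be the class of functions $g:\cH\to\R$ satisfying
\begin{align}\label{e.slope}
g(\iota)-g(\kappa)\leq\omega(\iota-\kappa)
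\end{align}
for all $\iota,\kappa$. These functions are uniformly Lipschitz and $\cC^*$-increasing. Since $\omega$ is subadditive, a function satisfying~\eqref{e.slope} on $\cC$ extends to the element $\kappa\mapsto\inf_{\mu\in\cC}\{g(\mu)+\omega(\kappa-\mu)\}$ of $\cA$. We use such extensions without changing notation.

\begin{lemma}\label{l.admissible}
Assume {\rm(A)} and let $\cB=\{p\in\cC:|p|_{L^{r^*}}\leq R\}$. If $r=1$, let $\cV=\{v\in\cC:|v|_{L^\infty}\leq\Lambda\}$, where $\Lambda$ is the Lipschitz constant of $\xi$ on $\{a\in\S^D_+:|a|\leq2R\}$. If $r>1$, let $\cV=\{v\in\cC:|v|_\cH\leq\Lambda\}$ with $\Lambda$ sufficiently large. Then $(\cB,\cV)$ is admissible and $\psi$ satisfies~\eqref{e.slope} on $\cC$.
\end{lemma}

\begin{proof}
Let $\xi_\eps(a)=\int\xi(a+\eps x)\eta(x)\d x$, where $\eta$ is a smooth probability density on $\S^D$ with compact support in the interior of $\S^D_+$. The function $\xi_\eps$ is smooth and proper, so $\nabla\xi_\eps$ is an increasing map from $\S^D_+$ to itself. For $p,p'\in\cB$, the path
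\[
v_\eps=\int_0^1\nabla\xi_\eps\big(\lambda p+(1-\lambda)p'\big)\d\lambda
\]
is therefore increasing and $\S^D_+$-valued. For small $\eps$, it is bounded pointwise by $\Lambda$ if $r=1$, and by $C(1+|p|^{r^*/2}+|p'|^{r^*/2})$ if $r>1$. Hence $v_\eps\in\cV$. We have $\int_0^1(\xi_\eps(p)-\xi_\eps(p'))=\la v_\eps,p-p'\ra$. By dominated convergence, any weak limit point of $v_\eps$ satisfies~\eqref{e.mv}.

The restriction of $\psi$ to $\cC^j$ has a gradient $p\in\cH^j$ at almost every interior point. Monotonicity gives $p\in(\cC^j)^{**}=\cC^j$, and the Lipschitz bound gives $|p|_{L^{r^*}}\leq R$. So $p\in\cB$. Integrating along segments yields~\eqref{e.slope} for almost every pair of points of $\cC^j$. By continuity, it holds on $\cC^j$ and then on $\cC$.
\end{proof}

\subsection{Existence and uniqueness}

Fix any admissible pair. The operators in~\eqref{e.T} map $\cA$ to itself and preserve order. They commute with translations and with the addition of constants, and $|T^\pm_\tau g-g|\leq C\tau$ uniformly over $g\in\cA$. We also have
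\begin{align}\label{e.order}
T^-_\tau\leq T^+_\tau,\qquad T^-_{\tau+\tau'}\leq T^-_\tau T^-_{\tau'},\qquad T^+_{\tau+\tau'}\geq T^+_\tau T^+_{\tau'} .
\end{align}
For the first inequality, note that the expressions in braces in~\eqref{e.T} for two slopes $p,p'$ agree at the velocity given by~\eqref{e.mv}. For the other two, use the same slope in both steps, together with $\tau\cV+\tau'\cV=(\tau+\tau')\cV$.

For $\btau=(\tau_1,\dots,\tau_n)$, write $T^\pm_\btau=T^\pm_{\tau_1}\cdots T^\pm_{\tau_n}$. Let $b=\sup_{p\in\cB}|p|_\cH$ and let $d$ be the diameter of $\cV$.

\begin{lemma}\label{l.gap}
For every $g\in\cA$, we have $0\leq T^+_\btau g-T^-_\btau g\leq bd\,(\sum_i\tau_i^2)^{1/2}$.
\end{lemma}

\begin{proof}
The lower bound follows from~\eqref{e.order}. For $\eps>0$, set $\omega_\eps(\kappa)=\max_{p\in\cB}\{\la p,\kappa\ra-\frac\eps2|p|_\cH^2\}$ and let $p_\kappa$ be the maximizer. By strong concavity, the value at any $p\in\cB$ is at most $\omega_\eps(\kappa)-\frac\eps2|p-p_\kappa|^2_\cH$. It follows that
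\[
\omega_\eps(\kappa+\iota)\leq\omega_\eps(\kappa)+\la p_\kappa,\iota\ra+\frac1{2\eps}|\iota|^2_\cH .
\]
Suppose that $g_1(\iota)-g_2(\kappa)\leq\omega_\eps(\iota-\kappa)+C$ for all $\iota,\kappa$. Choosing the slope $p=p_{\iota-\kappa}$ in both operators, we get
\begin{align*}
T^+_\tau g_1(\iota)-T^-_\tau g_2(\kappa)&\leq\sup_{v,v'\in\cV}\left\{\omega_\eps\big(\iota-\kappa+\tau(v-v')\big)-\tau\la p,v-v'\ra\right\}+C\\
&\leq\omega_\eps(\iota-\kappa)+C+\frac{\tau^2d^2}{2\eps}.
\end{align*}
By~\eqref{e.slope}, the supposition holds for $g_1=g_2=g$ and $C=\eps b^2/2$. Iterating and using $\omega_\eps(0)\leq0$, we obtain $T^+_\btau g-T^-_\btau g\leq\frac{\eps b^2}2+\frac{d^2}{2\eps}\sum_i\tau_i^2$. It remains to optimize over $\eps$.
\end{proof}

By~\eqref{e.order}, refining a subdivision $\btau$ of $[0,t]$ increases $T^-_\btau g$ and decreases $T^+_\btau g$. Lemma~\ref{l.gap} thus allows us to define
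\[
S_tg=\sup_\btau T^-_\btau g=\inf_\btau T^+_\btau g\in\cA,\qquad g\in\cA,
\]
where $\btau$ ranges over the subdivisions of $[0,t]$. The operator $S_t$ preserves order and commutes with translations and constants. Since $S_tS_{t'}g$ lies between $T^-_\btau T^-_{\btau'}g$ and $T^+_\btau T^+_{\btau'}g$, we have $S_tS_{t'}=S_{t+t'}$. Together with $T^-_t\leq S_t\leq T^+_t$, this shows that $(t,\kappa)\mapsto S_tg(\kappa)$ is Lipschitz. The convexity of $\cV$ gives a domain of dependence:
\begin{align}\label{e.dod}
S_tg(\kappa)-S_tg'(\kappa)\leq\sup_{\kappa+t\cV}(g-g').
\end{align}
As $\cV\subset\cC$, the values of $S_tg$ on $\cC$ depend only on those of $g$ on $\cC$.

\begin{proposition}\label{p.exist}
If $\psi$ satisfies~\eqref{e.slope} on $\cC$, then $f(t,\cdot)=S_t\psi$ is the only solution of~\eqref{e.minimax} with $f(0,\cdot)=\psi$. Moreover, $0\leq f(t,\cdot)-(T^-_{t/n})^n\psi\leq bd\,t\,n^{-1/2}$.
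\end{proposition}

\begin{proof}
The semigroup property shows that $S_t\psi$ solves~\eqref{e.minimax}. The operators $T^\pm_\tau$ preserve order on all functions on $\cC$, if infinite values are allowed. Hence any solution of~\eqref{e.minimax} lies, at time $t$, between $(T^-_{t/n})^n\psi$ and $(T^+_{t/n})^n\psi$. Both claims now follow from Lemma~\ref{l.gap}.
\end{proof}

\subsection{Relation to viscosity solutions}

\begin{proposition}\label{p.visc}
Let $g\in\cA$ and $F(t,\kappa)=S_tg(\kappa)$.
\begin{enumerate}
\item Suppose that $F-\phi$ has a local maximum (respectively, minimum) in $(0,\infty)\times\cH$ at a point where $\phi$ is Fr\'echet differentiable. Then, at this point, $\nabla\phi\in\cB$ and $\partial_t\phi\leq\bxi(\nabla\phi)$ (respectively, $\geq$).
\item The restriction of $F$ to $\R_+\times\cC$ is a viscosity solution of $\HJ(\H)$ for every continuous $\cC^*$-increasing $\H$ equal to $\bxi$ on $\cB$.
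\end{enumerate}
\end{proposition}

\begin{proof}
Part (1). Let $(t,\kappa)$ be a local maximum and $p=\nabla\phi(t,\kappa)$. For $\iota\in\cH$ and small $\eps>0$,
\[
\phi(t,\kappa)-\phi(t,\kappa-\eps\iota)\leq F(t,\kappa)-F(t,\kappa-\eps\iota)\leq\eps\,\omega(\iota).
\]
So $\la p,\iota\ra\leq\omega(\iota)$ for every $\iota$, and $p\in\cB$ by the separation theorem. Using this slope in $F(t,\cdot)\leq T^+_\tau F(t-\tau,\cdot)$ gives
\[
0\leq\sup_{v\in\cV}\{\phi(t-\tau,\kappa+\tau v)-\phi(t,\kappa)-\tau\la v,p\ra\}+\tau\bxi(p)=\tau\big(\bxi(p)-\partial_t\phi(t,\kappa)\big)+o(\tau).
\]
At a local minimum, use $\kappa+\eps\iota$ and $T^-_\tau$ instead.

Part (2). Suppose that $F-\phi$ has a local maximum relative to $(0,\infty)\times\cC$ at $z_0$. Let $Q$ be the affine function with value $F(z_0)$ and the same differential as $\phi$ at $z_0$, plus $M|z-z_0|^2$. For large $M$, there is a closed ball $B\subset(0,\infty)\times\cH$ centered at $z_0$ such that $F-Q\leq-|z-z_0|^2$ on $B\cap(\R\times\cC)$.

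Let $\Pi$ be the projection onto $\cC$. If $z=(s,\kappa)\in B$, then $(s,\Pi\kappa)\in B$. By Lipschitz continuity, $F-Q\leq-|z-z_0|^2+C|\kappa-\Pi\kappa|_\cH$ on $B$. Hence
\[
(F-Q)(z)-\frac1{2\eps}|\kappa-\Pi\kappa|_\cH^2\leq-|z-z_0|^2+\frac{C^2\eps}2,\quad\forall z\in B,
\]
and the left-hand side vanishes at $z_0$. By Stegall's principle~\cite{Ste} (see~\cite[Theorem~3.7]{CX}), we can subtract from it a linear form $(s_\eps,\iota_\eps)$ of norm at most $\eps$ so that the maximum over $B$ is attained, say at $z_\eps=(t_\eps,\kappa_\eps)$. The display shows that $z_\eps\to z_0$. For small $\eps$, part~(1) gives
\[
p_\eps:=\nabla Q(z_\eps)+\iota_\eps+\eps^{-1}(\kappa_\eps-\Pi\kappa_\eps)\in\cB,\qquad\partial_tQ(z_\eps)+s_\eps\leq\bxi(p_\eps)=\H(p_\eps).
\]
Since $\Pi\kappa_\eps-\kappa_\eps\in\cC^*$, we have $\H(p_\eps)\leq\H(\nabla Q(z_\eps)+\iota_\eps)$. Sending $\eps\to0$ yields $\partial_t\phi\leq\H(\nabla\phi)$ at $z_0$. At a local minimum, the penalty has the opposite sign and all inequalities are reversed.
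\end{proof}

A Lipschitz nonlinearity as in part~(2) always exists: by~\eqref{e.mv}, one can take
\[
\H(\kappa)=\sup_{p\in\cB}\inf_{v\in\cV}\{\bxi(p)+\la v,\kappa-p\ra\}.
\]
By (R1), it follows that \emph{the values of $S_tg$ on $\cC$ do not change if $(\cB,\cV)$ is replaced by an admissible pair $(\cB',\cV')$ with $\cB\subset\cB'$}.

\subsection{Convergence of approximations}

\begin{proof}[Proof of Theorem~\ref{t.pde}]
Everything except (3) follows from Lemma~\ref{l.admissible}, Propositions~\ref{p.exist} and~\ref{p.visc}, (R1) and (R2). We prove (3) in four steps.

Step 1. Set $\psi_j(\kappa)=\psi(\kappa^{(j)})$. By Jensen's inequality, $\cB$ is stable under $p\mapsto p^{(j)}$, so $\omega(\kappa^{(j)})\leq\omega(\kappa)$ and $\psi_j\in\cA$. As $S_t$ commutes with translations, $S_t\psi_j(\kappa)$ depends only on $\kappa^{(j)}$. We compose test functions on $\cH^j$ with the projection and apply Proposition~\ref{p.visc}~(1). This shows that the restriction of $S_t\psi_j$ to $\cC^j$ has all the properties in (R3). Therefore,
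\[
f_j\big(t,\mu^{(j)}\big)=S_t\psi_j(\mu),\quad\forall(t,\mu)\in\R_+\times\cC .
\]
By~\eqref{e.proj}, we have $\psi_j\leq\psi$ on $\cC$, and hence $f_j(t,\mu^{(j)})\leq f(t,\mu)$.

Step 2. Let $\|j_n\|\to0$. Write $(g_n)\succeq g$ if $\liminf_ng_n(\mu_n)\geq g(\mu)$ whenever $\mu_n\to\mu$ weakly in $\cC$. On $\cC$, the function $\psi=\sup_j\psi_j$ is weakly lower semicontinuous. Also, $\mu_n^{(j_n)}\to\mu$ weakly if $\mu_n\to\mu$ weakly. So $(\psi_{j_n})\succeq\psi$.

The relation $\succeq$ is preserved by $T^-_\tau$: fix $p$, choose nearly optimal velocities $v_n$, and extract weakly convergent subsequences in $\cV$. It follows that $\liminf_nS_t\psi_{j_n}(\mu)\geq(T^-_{t/k})^k\psi(\mu)$ for every $k$. Sending $k\to\infty$ proves the convergence.

Step 3. Let $r=1$. By~\eqref{e.dod},
\[
f(t,\mu)-f_j\big(t,\mu^{(j)}\big)\leq R\big|\mu-\mu^{(j)}\big|_{L^1}+Rt\sup_{v\in\cV}\big|v-v^{(j)}\big|_{L^1}.
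\]
Increments of $v\in\cV$ are positive semi-definite, so $|v(s)-v(s')|\leq|\tr v(s)-\tr v(s')|$. On a cell $[x,y)$ of $j$, this gives
\[
\int_x^y\big|v-v^{(j)}\big|\leq\int_x^y\!\!\int_x^y\frac{|\tr v(s)-\tr v(s')|}{y-x}\,\d s\,\d s'=\int_{(x,y)}\frac{2(s-x)(y-s)}{y-x}\,\d(\tr v)(s).
\]
The last integrand is at most $\|j\|/2$. Summing over the cells and using $0\leq\tr v\leq\sqrt D\Lambda$, we obtain~\eqref{e.rate}.

Step 4. If $g=\la p,\cdot\ra$ with $p\in\cB$, then $T^+_tg\leq g+t\bxi(p)\leq T^-_tg$, so $S_tg=g+t\bxi(p)$. Take $D=1$, $\xi(a)=a^2$ and $\psi=\la p,\cdot\ra$ with $p=\one_{[x,1)}$. Then
\[
f(t,0)-f_j(t,0)=t\,\big|p-p^{(j)}\big|_\cH^2 .
\]
This equals $t\|j\|/4$ if $x$ is the midpoint of a longest cell of $j$. For $x=1/3$, it equals $2t\|j\|/9$ for every dyadic partition. So the order in~\eqref{e.rate} is optimal.
\end{proof}

\subsection{Quantified comparison principle}

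In Section~\ref{s.spin}, we need to compare the solution with a maximum of smooth functions, and to keep track of a strict inequality.

Assume that $\cV$ is compact. Let $Z$ be a compact metric space, and let $k:Z\to[0,\infty]$ be lower semicontinuous and not identically infinite. For $z\in Z$, let $h_z:\R_+\times\cC\to\R$ be differentiable with $\nabla h_z\in\cB$. Assume that $h_z$ and its differential are jointly continuous in $(z,t,\mu)$, and that the differential is Lipschitz in $(t,\mu)$ uniformly in $z$. For a probability measure $\lambda$ on $Z$, set
\begin{align}\label{e.w}
w=\max_{z\in Z}\{h_z-k(z)\},\qquad\Gamma(t,\mu,\lambda)=\int\partial_th_z(t,\mu)\,\d\lambda-\bxi\left(\int\nabla h_z(t,\mu)\,\d\lambda\right).
\end{align}
We call $\lambda$ \emph{optimal at $(t,\mu)$} if it is carried by the maximizers that define $w(t,\mu)$. Equivalently, the nonnegative function $A(t,\mu,\lambda)=w(t,\mu)-\int(h_z(t,\mu)-k(z))\d\lambda$ vanishes. For the weak topology on $\lambda$, the function $\Gamma$ is continuous and $A$ is lower semicontinuous. In particular, optimality is a closed condition on $(t,\mu,\lambda)$.

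\begin{proposition}\label{p.comp}
Let $0\leq s<t_0$, $\mu_0\in\cC$, $\gamma\geq0$, and
\[
\Delta=\{(t,\mu):s\leq t\leq t_0,\ \mu\in\mu_0+(t_0-t)\cV\}.
\]
If $\Gamma(t,\mu,\lambda)\geq\gamma$ for every $(t,\mu)\in\Delta$ and every $\lambda$ optimal at $(t,\mu)$, then
\[
S_{t_0-s}[w(s,\cdot)](\mu_0)\leq w(t_0,\mu_0)-\gamma(t_0-s).
\]
\end{proposition}

\begin{proof}
Since $\nabla h_z\in\cB$, each $w(t,\cdot)$ satisfies~\eqref{e.slope}. Let $(t,\mu)\in\Delta$, $0<\tau\leq t-s$ and $p\in\cB$. Write $p_\lambda=\int\nabla h_z(t,\mu)\d\lambda\in\cB$. By Taylor's formula at $(t,\mu)$, for every $v\in\cV$,
\[
w(t-\tau,\mu+\tau v)-\tau\la v,p\ra\leq w(t,\mu)+\sup_\lambda\left\{-A-\tau\int\partial_th_z\,\d\lambda+\tau\la v,p_\lambda-p\ra\right\}+C\tau^2,
\]
where $\lambda$ ranges over the convex set on which $\int k\,\d\lambda<\infty$. The expression in braces is affine in $\lambda$, and it is affine and continuous in $v$ on the compact convex set $\cV$. By the minimax theorem~\cite{Fan}, we may exchange $\inf_v$ and $\sup_\lambda$. For each $\lambda$, we then use~\eqref{e.mv} to choose $v$ with $\la v,p_\lambda-p\ra=\bxi(p_\lambda)-\bxi(p)$. This gives
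\[
T^-_\tau[w(t-\tau,\cdot)](\mu)\leq w(t,\mu)-\inf_\lambda\,(A+\tau\Gamma)(t,\mu,\lambda)+C\tau^2 .
\]

Fix $\eta>0$. The set of $(t,\mu,\lambda)$ with $(t,\mu)\in\Delta$ and $\Gamma\leq\gamma-\eta$ is compact. By hypothesis $A>0$ on this set, so $A$ is bounded away from zero there. As $\Gamma$ is bounded, we have $A+\tau\Gamma\geq\tau(\gamma-\eta)$ for all $(t,\mu)\in\Delta$ and all $\lambda$, once $\tau$ is small. Iterating with $\tau=(t_0-s)/n$ yields
\[
(T^-_\tau)^n[w(s,\cdot)](\mu_0)\leq w(t_0,\mu_0)-(\gamma-\eta-C\tau)(t_0-s).
\]
We send $n\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Application to the spin glass setting}\label{s.spin}

We work at $t=1$ with finite spin measures of bounded support. They are normalized and rescaled in Section~\ref{s.end}.

\subsection{The bipartite model}

We first recall the initial condition $\psi_\pi=\bar F_1(0,\cdot)$ associated with a finite measure $\pi$ on $\R^D$. Let $\mu=\sum_{k=0}^n\mu_k\one_{[\zeta_k,\zeta_{k+1})}\in\cC$, where $0=\zeta_0<\dots<\zeta_{n+1}=1$, and set $\mu_{-1}=0$. With independent standard Gaussian vectors $z_k$, define
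\[
X_n=\log\int\exp\bigg(\sqrt2\sum_{k=0}^nx\cdot(\mu_k-\mu_{k-1})^{1/2}z_k-x\cdot\mu_nx\bigg)\d\pi(x),\qquad X_{k-1}=\frac1{\zeta_k}\log\E_{z_k}e^{\zeta_kX_k}.
\]
Then $\psi_\pi(\mu)=-\E X_0$, and $\psi_\pi$ extends to $\cC$ by continuity. It decreases when $\pi$ increases.

We write $\cQ$ for the cone $\cC$ with $D=1$, and we identify numbers with constant paths. The set $\cP=\{p\in\cQ:p\leq1\}$ is convex and compact in $L^2$. Let $\beta_x=\frac12(\delta_x+\delta_{-x})$, and set
\[
\pc=\psi_{\beta_1},\qquad\pc^*(p)=\sup_{q\in\cQ}\{\la p,q\ra-\pc(q)\},\qquad\psi_i=\psi_{\pi_i}\quad(i=1,2).
\]
We rely on three known results.
\begin{enumerate}
\item[(F1)] If $\pi$ is supported in the unit ball, then $\psi_\pi$ is $\cC^*$-increasing and $1$-Lipschitz in $L^1$. It is Fr\'echet differentiable on $\cC$, and $\nabla\psi_\pi$ is an $L^2$-Lipschitz map into $\{p\in\cC:|p|_{L^\infty}\leq1\}$ \cite[Proposition~3.6 and Corollary~5.2]{CM25}.
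\item[(F2)] The function $\pc$ is convex on $\cQ$; see \cite[Proposition~2.2]{CIM} or \cite{HoConc}.
\item[(F3)] Let $\pi_2$ be supported in $[-1,1]$, and let $z,g_1,\dots,g_N$ be independent standard Gaussian vectors in $\R^N$. For $a\geq0$, set
\[
G_N(a)=-\frac1N\E\log\int e^{\sqrt{2a}\,z\cdot\sigma-a|\sigma|^2}\prod_{i=1}^N\Big(e^{-|\sigma|^2/N}\cosh\big(\sqrt{2/N}\,g_i\cdot\sigma\big)\Big)\d\pi_2^{\otimes N}(\sigma).
\]
Then, by \cite[Theorem~1.4]{CM26} at $t=1$ and $q=(0,a)$,
\begin{align}\label{e.G}
\lim_{N\to\infty}G_N(a)=G(a):=\max_{p\in\cP}\{\psi_2(a+p)-\pc^*(p)\}.
\end{align}
\end{enumerate}

In~\cite{CM26}, the measure is normalized and $p$ ranges over all bounded paths in $\cQ$. Normalization shifts both sides of~\eqref{e.G} by the same constant. Since $0\leq\pc(q)\leq|q|_{L^1}$, testing with multiples of $\one_{[s,1)}$ shows that $\pc^*=\infty$ on $\cQ\setminus\cP$. The same bounds give $\pc^*\geq0=\pc^*(0)$. We denote by $M(a)$ the set of maximizers in~\eqref{e.G}, which is nonempty by compactness and semicontinuity.

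For $x,y\geq0$ and $\zeta\in(0,1)$, the recursion gives
\begin{align}\label{e.1rsb}
\pc\big(y+x\one_{[\zeta,1)}\big)=y+x-\frac1\zeta\E_{z_0}\log\E_{z_1}\cosh^\zeta\big(\sqrt{2y}\,z_0+\sqrt{2x}\,z_1\big).
\end{align}
The derivative in $x$ at $0$ is $(1-\zeta)\theta(y)$, where $\theta(y)=\E\tanh^2(\sqrt{2y}\,z_0)$. Hence $\nabla\pc(y)$ is the constant path $\theta(y)$.

By (F1) and (F2), we have
\begin{align}\label{e.biconj}
\pc(q)=\max_{p\in\cP}\{\la p,q\ra-\pc^*(p)\},\quad\forall q\in\cQ .
\end{align}
Let $\partial\pc(q)$ be the set of maximizers. It consists of those $p\in\cP$ with $\pc\geq\pc(q)+\la p,\cdot-q\ra$ on $\cQ$. It contains $\nabla\pc(q)$, and it may contain other points because $\cQ$ has empty interior.

\begin{lemma}\label{l.subgrad}
Let $p\in\partial\pc(q)$ and $p'\in\partial\pc(q')$.
\begin{enumerate}
\item The path $\nabla\pc(q)-p$ lies in $\cQ^*$ and is orthogonal to $q$. Also, $\pc^*(\nabla\pc(q))=\pc^*(p)$.
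\item We have $\la p-p',q-q'\ra\geq0$, and equality implies $\nabla\pc(q)=\nabla\pc(q')$.
\item If $q$ is a positive constant, then $p$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1). Evaluate the subgradient inequality at $q+\eps q''$ with $q''\in\cQ$ and at $(1\pm\eps)q$, and send $\eps\to0$. The last claim follows since both paths are maximizers in~\eqref{e.biconj}.

Part (2). Add the two subgradient inequalities. In the case of equality, $\pc$ is affine on the segment $[q,q']$. Then $\nabla\pc(q)\in\partial\pc(q')$ and $\nabla\pc(q')\in\partial\pc(q)$. By part~(1), the difference of the two gradients lies in $\cQ^*\cap(-\cQ^*)=\{0\}$.

Part (3). By part~(1), $\theta(q)=\int p$ and $0\leq\la\theta(q)-p,p\ra=(\int p)^2-\int p^2$.
\end{proof}

\subsection{Choice of the second layer}

We set
\[
m(c)=\inf_{a\geq0}\{G(a)-ca\}.
\]

\begin{proposition}\label{p.phases}
There are $\ell\in(0,1)$, $K>0$ and $c<\ell^2$ such that the following holds for $\pi_2=\beta_1+e^{-K}\beta_\ell$. The function $m$ is finite on $(-\infty,\ell^2)$, and the infimum $m(c)$ is attained at two points $0<a_0<a_1$ with $M(a_0)\cap M(a_1)=\emptyset$.
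\end{proposition}

\begin{proof}
Define $G_\circ$ and $M_\circ$ as in~\eqref{e.G}, with $\pc$ in place of $\psi_2$. By Lemma~\ref{l.rsb}, we can fix $\ell\in(0,1)$ and $\eps>0$ so that the minimizers of $G_\circ(a)-\ell^2a$ form a nonempty subset of $(0,\eps)$, and $M_\circ(a)$ contains no constant path for $a\leq\eps$. We show that every large $K$ works.

Step 1. We collect estimates on $\psi_2$. Comparing the integrands in the recursion, and using $\cosh(\ell x)\leq\cosh x$, gives
\begin{align}\label{e.small}
0\leq\pc(q)-\psi_2(q)\leq e^{-K+|q|_{L^\infty}},\qquad\psi_2(q)\leq K+\pc(\ell^2q).
\end{align}
For a constant $a\geq0$ and a standard Gaussian $z$,
\[
\psi_2(a)=-\E\log\big(e^{-a}\cosh(\sqrt{2a}\,z)+e^{-K-\ell^2a}\cosh(\ell\sqrt{2a}\,z)\big).
\]
We have $\psi_2(a)\leq G(a)\leq\psi_2(a)+1$ and $\frac12e^{|x|}\leq\cosh x\leq e^{|x|}$. Hence $G(0)\leq1$ and
\begin{align}\label{e.Gbounds}
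\min\{a,K+\ell^2a\}-\sqrt{2a}-1\leq G(a)\leq K+\ell^2a-\ell\sqrt a+2 .
\end{align}
Using $\cosh x\leq e^{(1-\ell)|x|}\cosh(\ell x)$ and $\log(1+x)\leq x$, we also get
\begin{align}\label{e.large}
0\leq K+\pc(\ell^2a)-\psi_2(a)\leq e^{K-(1-\ell^2)a}\,\E e^{(1-\ell)\sqrt{2a}|z|}\leq2e^{K-2\ell(1-\ell)a}.
\end{align}
For $p\in\cP$, it follows from~\eqref{e.proj}, \eqref{e.small} and (F1) that
\[
\psi_2\big(a+\textstyle\int p\big)\leq\psi_2(a+p)\leq K+\pc(\ell^2a)+\ell^2\int p .
\]
Since $\theta(y)\to1$ as $y\to\infty$, this and~\eqref{e.large} imply
\begin{align}\label{e.linear}
\lim_{K\to\infty}\ \sup_{a\geq K^2/4}\ \sup_{p\in\cP}\Big|\psi_2(a+p)-\psi_2(a)-\ell^2\textstyle\int p\Big|=0 .
\end{align}

Step 2. We choose $c$. Fix $\bar a\geq\eps$ such that $(1-\ell^2)a-\sqrt{2a}>2$ for all $a\geq\bar a$. For $c<\ell^2$, let $m_0(c)$ and $m_1(c)$ be the infima of $G(a)-ca$ over $[0,\bar a]$ and over $[\bar a,\infty)$. By~\eqref{e.Gbounds},
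\[
G(a)-ca\geq\min\{(1-\ell^2)a,K\}+(\ell^2-c)a-\sqrt{2a}-1 .
\]
So both infima are attained. They are concave, hence continuous, in $c$.

For large $K$, the right-hand side above exceeds $1$ on $[\bar a,K^2/4]$. When $c=\ell^2-3/K$, it exceeds $1$ on all of $[\bar a,\infty)$, so that $m_1(c)>1\geq m_0(c)$. As $c\uparrow\ell^2$, the upper bound in~\eqref{e.Gbounds} gives $m_1(c)\to-\infty$, while $m_0(c)$ stays bounded. Hence $m_0(c)=m_1(c)\leq1$ for some $c\in(\ell^2-3/K,\ell^2)$. For this $c$, the infimum $m(c)$ is attained at some $a_0\leq\bar a$ and at some $a_1>K^2/4$.

Step 3. We let $K\to\infty$. By~\eqref{e.small}, $G\to G_\circ$ uniformly on $[0,\bar a]$. So every limit point $a_*$ of $a_0$ minimizes $G_\circ(a)-\ell^2a$ and lies in $(0,\eps)$. In particular, $a_0>0$ for large $K$.

Suppose that $p_K\in M(a_0)\cap M(a_1)$ along a sequence $K\to\infty$. We may assume that $a_0\to a_*$ and $p_K\to p$. By~\eqref{e.small} and the lower semicontinuity of $\pc^*$, we have $p\in M_\circ(a_*)$, so $p$ is not constant. In the same way, \eqref{e.linear} at $a_1$ shows that $p$ maximizes $\ell^2\int p-\pc^*(p)$, that is, $p\in\partial\pc(\ell^2)$. This contradicts Lemma~\ref{l.subgrad}~(3).
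\end{proof}

We fix these $\pi_2,c,a_0,a_1$. The next lemma says that the second layer has the same mean overlap in both phases.

\begin{lemma}\label{l.mean}
For $i\in\{0,1\}$ and $p\in M(a_i)$, we have $\int_0^1\nabla\psi_2(a_i+p)=c$.
\end{lemma}

\begin{proof}
The function $x\mapsto\sqrt2\,x\,z\cdot\sigma+x^2(N-|\sigma|^2)$ is convex when $|\sigma|^2\leq N$. By H\"older's inequality, $x\mapsto G_N(x^2)-x^2$ is concave on $\R_+$. By (F3), so is $x\mapsto G(x^2)-x^2$. Hence, with $x_i=\sqrt{a_i}>0$, there are $y,C\in\R$ such that
\[
G(x^2)-cx^2\leq m(c)+y(x-x_i)+C(x-x_i)^2,\quad\forall x\geq0 .
\]
The left-hand side is at least $m(c)$, so $y=0$. It is also at least $\psi_2(x^2+p)-\pc^*(p)-cx^2$, with equality at $x_i$. The derivative of this last function must therefore vanish at $x_i$, which is the claim.
\end{proof}

\subsection{Upper bound on the solution}

For $L>1$ with $L^2\geq a_1$, we take
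\[
\pi_1=\beta_1+e^{cL^2}(\delta_L+\delta_{-L}),
\]
and we let $f$ solve~\eqref{e.HJ} with $\xi(a)=a_{11}a_{22}$ and $\psi=\psi_{\pi_1\otimes\pi_2}$. By (F1) and scaling, (A) holds with $r=1$.

\begin{proposition}\label{p.upper}
There is $\gamma_0>0$, independent of $L$, such that $f(1,0)\leq m(c)-\gamma_0$.
\end{proposition}

\begin{proof}
Step 1. We remove the dependence on $L$. For every $R>0$, the pair
\[
\cB_R=\{p\in\cC:|p|_{L^\infty}\leq R\},\qquad\cV_R=\{\diag(v_1,v_2):v_1,v_2\in R\,\cP\}
\]
is admissible, because~\eqref{e.mv} holds with $v=\frac12\diag(p_{22}+p'_{22},\,p_{11}+p'_{11})$. The set $\cV_R$ is compact.

Write $q_1,q_2\in\cQ$ for the diagonal entries of $\mu\in\cC$. For diagonal $\mu$, the recursion gives $\psi(\mu)=\psi_1(q_1)+\psi_2(q_2)$. It also gives $\psi_{\delta_L}(q)=L^2\int q$, and so
\[
\psi_1(q)\leq\min\big\{\pc(q),\,L^2\big(\textstyle\int q-c\big)\big\}.
\]
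We average these two bounds with weights $1-a_i/L^2$ and $a_i/L^2$, and use $\pc\geq0$. For diagonal $\mu$, this yields
\[
\psi(\mu)\leq\Psi(\mu):=\min_{i\in\{0,1\}}a_i\big(\textstyle\int q_1-c\big)+\pc(q_1)+\psi_2(q_2).
\]
By~\eqref{e.dod} with $R$ large, $f(1,0)\leq S_1\Psi(0)$. The function $\Psi$ does not depend on $L$, and it satisfies (A) with $r=1$ and $R=a_1+2$. By the observation after Proposition~\ref{p.visc}, we may use this value of $R$ from now on. It remains to show that $S_1\Psi(0)<m(c)$.

Step 2. We bound $S_t\Psi$ by each of the two phases. For $i\in\{0,1\}$ and $p\in\cP$, set
\[
h_{i,p}(t,\mu)=\la a_i+p,q_1\ra-ca_i+\psi_2\big(q_2+t(a_i+p)\big),\qquad w_i=\max_{p\in\cP}\{h_{i,p}-\pc^*(p)\}.
\]
This is the type of formula introduced in~\cite{CM26}. We have $w_i(1,0)=m(c)$, and $w_i(0,\cdot)\geq\Psi$ by~\eqref{e.biconj}. With $\rho_{i,p}=\nabla\psi_2(q_2+t(a_i+p))\in\cP$,
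\[
\nabla h_{i,p}=\diag(a_i+p,\rho_{i,p})\in\cB_R,\qquad\partial_th_{i,p}=\la a_i+p,\rho_{i,p}\ra .
\]
By (F1), the regularity assumptions of Proposition~\ref{p.comp} hold.

Let $p$ be a maximizer for $w_i(t,\mu)$. Comparing it with $p+\eps(p'-p)$ and using the convexity of $\pc^*$, we get $\la p'-p,q_1+t\rho_{i,p}\ra\leq\pc^*(p')-\pc^*(p)$ for all $p'\in\cP$. In other words,
\begin{align}\label{e.foc}
p\in\partial\pc(q_1+t\rho_{i,p}).
\end{align}
For $w_i$, the quantity in~\eqref{e.w} is
\[
\Gamma=\frac12\iint\la p-p',\rho_{i,p}-\rho_{i,p'}\ra\,\d\lambda(p)\,\d\lambda(p').
\]
If $t>0$ and $\lambda$ is optimal, it is nonnegative by~\eqref{e.foc} and Lemma~\ref{l.subgrad}~(2). We apply Proposition~\ref{p.comp} with $\gamma=0$ and send $s\to0$, using $|w_i(s,\cdot)-w_i(0,\cdot)|\leq Cs$. This gives
\begin{align}\label{e.below}
S_t\Psi\leq w_i(t,\cdot)\quad\text{on $\cC$, for all $t\geq0$ and $i\in\{0,1\}$}.
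\end{align}

Step 3. We show that the jump between the phases has the forbidden sign. We work at $(t,\mu)=(1,0)$, where the set of maximizers for $w_i$ is $M(a_i)$. Let $p_i\in M(a_i)$ and $\rho_i=\rho_{i,p_i}$. We claim that
\begin{align}\label{e.jump}
\big\la(a_0+p_0)-(a_1+p_1),\ \rho_0-\rho_1\big\ra>0 .
\end{align}
By Lemma~\ref{l.mean}, the left-hand side equals $\la p_0-p_1,\rho_0-\rho_1\ra$. By~\eqref{e.foc}, $p_i\in\partial\pc(\rho_i)$. If~\eqref{e.jump} fails, Lemma~\ref{l.subgrad}~(2) gives $\nabla\pc(\rho_0)=\nabla\pc(\rho_1)=:\hat p$. By Lemma~\ref{l.subgrad}~(1) and the monotonicity of $\psi_2$,
\[
\psi_2(a_i+\hat p)-\pc^*(\hat p)\geq\psi_2(a_i+p_i)-\pc^*(p_i),\qquad i\in\{0,1\}.
\]
Then $\hat p\in M(a_0)\cap M(a_1)$, contradicting Proposition~\ref{p.phases}.

Step 4. The average $w=\frac12(w_0+w_1)$ has the form~\eqref{e.w}, with $Z=\cP^2$,
\[
h_{(p_0,p_1)}=\tfrac12(h_{0,p_0}+h_{1,p_1}),\qquad k(p_0,p_1)=\tfrac12\big(\pc^*(p_0)+\pc^*(p_1)\big).
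\]
Given $\lambda$, sample $(p_0,p_1)$ from $\lambda$ and an independent uniform $I\in\{0,1\}$. Set $X=a_I+p_I$ and $Y=\rho_{I,p_I}$, and let $(I',X',Y')$ be an independent copy of $(I,X,Y)$. Then
\[
\Gamma=\E\la X,Y\ra-\la\E X,\E Y\ra=\tfrac12\E\la X-X',Y-Y'\ra .
\]
Suppose that $(t,\mu)=(1,0)$ and $\lambda$ is optimal. The last inner product is nonnegative when $I=I'$, by Step~2, and positive when $I\neq I'$, by~\eqref{e.jump}. So $\Gamma>0$.

Recall that $\Gamma$ is continuous and that optimality is a closed condition. By compactness, there is $\gamma>0$ such that $\Gamma(t,\mu,\lambda)\geq\gamma$ for all $(t,\mu)$ near $(1,0)$ and all $\lambda$ optimal at $(t,\mu)$. So Proposition~\ref{p.comp} applies with $(t_0,\mu_0)=(1,0)$ and some $s<1$. Together with~\eqref{e.below}, it gives
\[
S_1\Psi(0)=S_{1-s}[S_s\Psi](0)\leq S_{1-s}[w(s,\cdot)](0)\leq m(c)-\gamma(1-s).\qedhere
\]
\end{proof}

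\subsection{Lower bound on the free energy}

\begin{proposition}\label{p.lower}
For the measures $\pi_1,\pi_2$ above, $\displaystyle\liminf_{L\to\infty}\liminf_{N\to\infty}\bar F_N(1,0)\geq m(c)$.
\end{proposition}

\begin{proof}
Let $\mathcal Z$ be the integral in~\eqref{e.FN} at $t=1$. We split it according to the positions and signs $\eta\in\{-1,0,1\}^N$ of the large spins. Let $k$ be the number of nonzero entries of $\eta$, let $a=kL^2/N\in[0,L^2]$, and let $g_i$ be the $i$-th row of the disorder. Integrating out the Ising spins gives $\mathcal Z=\sum_\eta e^{caN}\mathcal Z_\eta$, where
\[
\mathcal Z_\eta=\int e^{\sqrt{2/N}\,L\sum_i\eta_ig_i\cdot\sigma-a|\sigma|^2}\prod_{i:\,\eta_i=0}\Big(e^{-|\sigma|^2/N}\cosh\big(\sqrt{2/N}\,g_i\cdot\sigma\big)\Big)\d\pi_2^{\otimes N}(\sigma).
\]
The vector $\sqrt{2/N}\,L\sum_i\eta_ig_i$ has the law of $\sqrt{2a}\,z$, and it is independent of the rows with $\eta_i=0$. Compared with the product in (F3), $k$ factors are missing, and each of them is at least $e^{-1}$. Hence
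\[
\E\log\mathcal Z_\eta\leq k-NG_N(a).
\]
The gradient of $\log\mathcal Z_\eta$ in the disorder has squared norm at most $2(N-k)+2kL^2\leq2N(1+a)$. By Gaussian concentration, for $s\in(0,1)$,
\[
e^{scaN}\,\E\mathcal Z_\eta^s\leq\exp\Big(sN\big(ca+aL^{-2}-G_N(a)+s(1+a)\big)\Big).
\]

Take $s$ with $c+3s<\ell^2$, and then $L$ with $L^{-2}\leq s$. Gaussian integration by parts shows that $G_N$ is $1$-Lipschitz, so the convergence in (F3) is uniform on $[0,L^2]$. Thus $G_N(a)\geq(c+3s)a+m(c+3s)-o(1)$ uniformly in $\eta$, and
\[
e^{scaN}\,\E\mathcal Z_\eta^s\leq e^{sN(s-m(c+3s)+o(1))}\,e^{-s^2L^2k}.
\]
By Jensen's inequality and the subadditivity of $x\mapsto x^s$, we have $\E\log\mathcal Z\leq\frac1s\log\sum_\eta e^{scaN}\E\mathcal Z_\eta^s$. Since $\sum_\eta e^{-s^2L^2k}=(1+2e^{-s^2L^2})^N$, we obtain
\[
\liminf_{N\to\infty}\bar F_N(1,0)\geq m(c+3s)-s-\frac2se^{-s^2L^2}.
\]
We send $L\to\infty$ and then $s\to0$. The function $m$ is concave and finite near $c$, so it is continuous at $c$.
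\end{proof}

\subsection{Proof of the main result}\label{s.end}

\begin{proof}[Proof of Theorem~\ref{t.counter}]
By Propositions~\ref{p.upper} and~\ref{p.lower}, we can fix $L$ so large that
\[
\liminf_{N\to\infty}\bar F_N(1,0)>f(1,0).
\]
Normalizing $\pi_1$ and $\pi_2$ adds the same constant to $\bar F_N$, to $\psi$ and hence to $f$. Next, divide all spins by $\lambda=2L$, and mark the new objects with a prime. Then $\bar F'_N(\lambda^4,0)=\bar F_N(1,0)$ and $\psi'(\lambda^2\mu)=\psi(\mu)$. Since $\xi$ is homogeneous of degree two, replacing $(\cB,\cV)$ by $(\lambda^{-2}\cB,\lambda^{-2}\cV)$ in~\eqref{e.T} shows that $f'(\lambda^4t,\lambda^2\mu)=f(t,\mu)$.

The new spin measures are symmetric, and each is supported on four points of $[-\frac12,\frac12]$. By (F1), $\psi'$ satisfies (A) with $r=R=1$. By Theorem~\ref{t.pde}~(1), $f'$ is the viscosity solution of~\cite[Theorem~4.7]{CX}. The strict inequality holds for this model at $t=\lambda^4$.
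\end{proof}

\appendix

\section{Replica symmetry breaking with two Ising layers}\label{s.rsb}

Recall that $G_\circ(a)=\max_{p\in\cP}\{\pc(a+p)-\pc^*(p)\}$ and that $M_\circ(a)$ is the set of maximizers. Step~1 below reduces to the well-known instability of the replica-symmetric solution of the Sherrington--Kirkpatrick model~\cite{AT,Ton}. We include a short proof.

\begin{lemma}\label{l.rsb}
There are $\eps>0$ and $\ell\in(0,1)$ such that $M_\circ(a)$ contains no constant path for $a\in[0,\eps]$, and the minimizers of $G_\circ(a)-\ell^2a$ over $\R_+$ form a nonempty subset of $(0,\eps)$.
\end{lemma}

\begin{proof}
Step 1. Let $q\in\cQ$ and $p=\nabla\pc(q)$. Then $\pc^*(p)=\la p,q\ra-\pc(q)$ and $\pc(p)\geq\pc(q)+\la p,p-q\ra$. Hence
\[
G_\circ(0)\geq2\pc(q)+|p|_{L^2}^2-2\la p,q\ra\geq\Phi(q):=2\pc(q)-|q|_{L^2}^2 .
\]
Suppose that a constant $x$ belongs to $M_\circ(0)$. As $\pc^*(x)\geq x^2-\pc(x)$, we have $G_\circ(0)\leq\Phi(x)$. So $x$ maximizes $\Phi$ over $\cQ$.

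Along constant paths $y$, the derivative of $\Phi$ is $2\theta(y)-2y$, and $\theta(y)\sim2y$ as $y\to0$. Therefore $x>0$ and $\theta(x)=x$. Set $U(z)=\log\cosh(\sqrt{2x}\,z)$, with $z$ a standard Gaussian. By~\eqref{e.1rsb}, as $\zeta\to0$,
\[
\Phi\big(x\one_{[\zeta,1)}\big)=\Phi(x)+\zeta\big(x^2-\Var U(z)\big)+O(\zeta^2).
\]
The function $U$ is even and is not a quadratic polynomial. Its Hermite expansion thus gives
\[
\Var U(z)<\tfrac12\E U'(z)^2=x\,\theta(x)=x^2 .
\]
This contradicts the maximality of $x$. So $M_\circ(0)$ contains no constant path. Since $\pc^*$ is lower semicontinuous, limits of maximizers are maximizers. Hence there is $\eps>0$ such that $M_\circ(a)$ contains no constant path for $a\leq\eps$.

Step 2. By (F1) and (F2), $G_\circ$ is convex, increasing and $1$-Lipschitz. Suppose that it is affine on $[0,\eps]$, and take $p\in M_\circ(\eps/2)$. The convex function $a\mapsto\pc(a+p)-\pc^*(p)$ lies below $G_\circ$ and touches it at $\eps/2$. So it is also affine on $[0,\eps]$.

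On the other hand, $\pc(a+p)=a-\E V(\sqrt{2a}\,z)$ for a $1$-Lipschitz function $V$ with $V(0)=-\pc(p)$. This follows from the recursion for step paths, and from the Arzel\`a--Ascoli theorem in general. Hence $a\mapsto\pc(a+p)$ is real-analytic on $(0,\infty)$, and it must be affine on $\R_+$. This is impossible, because
\[
\pc(a+p)=\pc(a)+O(1)=a-\sqrt{2a}\,\E|z|+O(1),\quad\text{as }a\to\infty .
\]
We conclude that $0\leq G_\circ'(0+)<G_\circ'(\eps-)\leq1$. Any $\ell>0$ with $\ell^2$ strictly between these two slopes has the required property.
\end{proof}

\end{document}
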